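\documentclass[11pt]{amsart}
\usepackage{amssymb}

\newtheorem{maintheorem}{Theorem}
\renewcommand{\themaintheorem}{\Alph{maintheorem}}
\numberwithin{equation}{section}
\newtheorem{proposition}[equation]{Proposition}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{corollary}[equation]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[equation]{Definition}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\TT}{\mathbb{T}}
\newcommand{\CP}{\mathbb{CP}}
\newcommand{\CX}{\mathcal{X}}
\newcommand{\CK}{\mathcal{K}}
\newcommand{\CR}{\mathcal{R}}
\newcommand{\Mbar}{\overline{\mathcal{M}}}
\newcommand{\GG}{\mathsf{G}}
\newcommand{\Yh}{\widehat{Y}}
\newcommand{\Fh}{\widehat{F}}
\newcommand{\bull}{\bullet}
\newcommand{\Wedge}{{\textstyle\bigwedge}}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\spe}{sp}
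\DeclareMathOperator{\SL}{SL}

\begin{document}

\title{Relations with integer coefficients among the strata of $\Mbar_{1,n}$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We construct an infinite family of new relations among the strata of
$\Mbar_{1,n}$ in integral cohomology. Together with the WDVV relation and
Getzler's relation, they generate all relations, up to a factor $24$ which
is independent of $n$. In general, the new relations fail modulo algebraic
equivalence.
\end{abstract}

\maketitle

This paper is concerned with the linear relations among the boundary strata
of $\Mbar_{1,n}$. Getzler (Theorem 1.8 of \cite{Getzler}) discovered that
the cycle
$$
\GG = 12\delta_{2,2} - 4\delta_{2,3} - 2\delta_{2,4} + 6\delta_{3,4} +
\delta_{0,3} + \delta_{0,4} - 2\delta_\beta
$$
vanishes in $H^4(\Mbar_{1,4},\Q)$. Pandharipande \cite{Pandharipande} showed
that this relation is a rational equivalence. Petersen \cite{Petersen}
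proved Getzler's claim that, over $\Q$, every relation among the strata of
$\Mbar_{1,n}$ follows from it and the WDVV relation.

Keel's theorem in genus $0$ holds over $\Z$ \cite{Keel}. In genus $1$,
Battistella and Di Lorenzo \cite{BDL} have calculated the integral Chow ring
for $n\le6$; they find that $2\GG$ is rationally equivalent to zero,
although $\GG$ is not. Since automorphism groups in genus $1$ have order
dividing $12$, one might expect Petersen's theorem to hold once $6$ is
inverted. We show that there is no $N$ such that it holds over $\Z[1/N]$ for
all $n$, and we find the missing relations.

Label the marked points $0,1,\dots,n-1$. Let $[A_0|A_1|\cdots|A_d]$ be the
stratum whose general point is a circle of $d+1$ rational curves, carrying
the sets of marked points $A_0,\dots,A_d$ in this cyclic order. If
$2\le t\le m$ and $J\subset\{1,\dots,2m\}$ has $m-t$ elements, define an
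$m$-dimensional cycle in $\Mbar_{1,2m+1}$ by
$$
Z_{m,J} = \sum_\pi \sgn(\pi) \,
\bigl[\, 0 \,\big|\, \pi(1)\,\pi(2) \,\big|\, \pi(3)\,\pi(4) \,\big|
\cdots \big|\, \pi(2m-1)\,\pi(2m) \,\bigr] .
$$
The sum is over the permutations $\pi$ of $\{1,\dots,2m\}$ such that
$$
\pi(1)<\pi(3)<\dots<\pi(2m-1) , \qquad
J\subset\{\pi(1),\pi(3),\dots,\pi(2m-1)\} .
$$

A combination of strata of $\Mbar_{g,r}$ \emph{induces} combinations of
strata of $\Mbar_{1,n}$ as follows: choose a stable graph, a vertex of genus
$g$ and $r$ of its flags, pull back by the map forgetting the other flags,
and push forward by the gluing map. The \emph{WDVV relations} are the cycles
induced by the difference of two boundary points of $\Mbar_{0,4}$.

\begin{maintheorem} \label{A}
The cycle $Z_{m,J}$ vanishes in $H^{2m+2}(\Mbar_{1,2m+1},\Z)$, and
$tZ_{m,J}$ is a sum of WDVV relations. If $rZ_{m,J}$ is algebraically
equivalent to zero, then $t$ divides $24r$.
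\end{maintheorem}

\begin{maintheorem} \label{B}
Let $x$ be an integer combination of strata of $\Mbar_{1,n}$ which vanishes
in rational cohomology. Then $24x$ is an integer combination of WDVV
relations and of cycles induced by $\GG$ and the $Z_{m,J}$.
\end{maintheorem}

In particular, these three families generate all relations over $\Z[1/6]$.
Over $\Q$, the third family is redundant, and we recover Petersen's
description of the relations, which is not used in the proof. We can also
measure the contribution of the third family exactly. Let $\mu(n,t)$ be the
multiplicity of the representation $\Sym^{2t}\Q^2$ of $\SL_2(\Z)$ in the
rational cohomology of a smooth fibre of $\Mbar_{1,n}\to\Mbar_{1,1}$; it is
non-zero precisely when $2t<n$.

\begin{maintheorem} \label{C}
The group of relations among strata in $H^\bull(\Mbar_{1,n},\Z[1/6])$,
modulo those which follow from the WDVV relation and Getzler's relation, is
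isomorphic to
$$
\bigoplus_{t\ge1} (\Z/t\Z)^{\mu(n,t)} \otimes \Z[1/6] .
$$
It injects into the Griffiths group of $\Mbar_{1,n}$, tensored with
$\Z[1/6]$. Thus, if $p\ge5$ is prime, the two older relations suffice over
$\Z_{(p)}$ if and only if $n\le2p$.
\end{maintheorem}

The first few of these groups are as follows:
$$
\begin{array}{|c|c|c|c|c|} \hline
n\le10 & n=11 & n=12 & n=13 & n=14 \\ \hline
0 & \Z/5 & (\Z/5)^{22} & (\Z/5)^{561} & (\Z/5)^{12584} \\ \hline
\end{array}
$$
For $n=11$, the generator is $Z_{5,\emptyset}$. This is also the first $n$
for which a cusp form contributes to the cohomology of $\Mbar_{1,n}$, and a
cycle of order $5$ in codimension $6$ is in keeping with Ramanujan's
congruence $\tau(\ell)\equiv\ell^5+\ell^6\pmod5$. We make no use of this
observation.

At the primes $2$ and $3$, our results are less precise. Theorem \ref{A}
gives new relations of unbounded order at these primes too, and Theorem
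\ref{B} shows that the group of relations still unaccounted for has exponent
dividing $24$, but we do not determine this group.

We work over $\mathbb{C}$, with integer coefficients unless others are
indicated. The cohomology $H^\bull$ and Chow groups $A^\bull$ of a smooth
quotient stack, and algebraic equivalence on it, are defined as in
\cite{EG}: in any given degree, the stack is replaced by a smooth variety,
open in a vector bundle over it, whose complement has high codimension. Over
$\Z[1/6]$, the cohomology of $\Mbar_{1,n}$ is that of its coarse moduli
space.

\section{Cycles on the boundary of $\Mbar_{1,n}$}

In this section, we reduce the study of $\Mbar_{1,n}$ to that of a smaller
space, whose boundary is toric.

Put $n=k+1$, and consider the map $\Mbar_{1,n}\to\Mbar_{1,1}$ which
remembers only the point $0$. Let $\Fh_n$ be a smooth fibre, and let $\Yh_n$
be the fibre over the nodal cubic. The map $\nu:\Yh_n\to\Mbar_{1,n}$ is an
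\'etale double cover of the divisor $\Delta_0$ of curves with a
non-separating node; denote its involution by $\iota$. The strata of $\Yh_n$
correspond to stable graphs with an oriented circuit, and each open stratum
is a product of spaces $\mathcal{M}_{0,r}$.

\begin{lemma} \label{units}
Let $Y$ be a variety stratified by complements of affine hyperplane
arrangements. Then $A_d(Y)$ is the free abelian group on the strata of
dimension $d$, modulo the divisors of units on the strata of dimension
$d+1$.
\end{lemma}
\begin{proof}
If $V$ is an arrangement complement of dimension $r$, then $A_d(V)=0$ for
$d<r$, and the higher Chow group $A_d(V,1)$ vanishes for $d<r-1$. This
follows from the localization sequence, by removing one hyperplane at a
time. Moreover, $A_{r-1}(V,1)$ is the group of units of $V$. Now apply the
localization sequence to the filtration of $Y$ by the dimension of its
strata.
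\end{proof}

The units on $\mathcal{M}_{0,r}$ are generated by constants and
cross-ratios, so we obtain the following result.

\begin{corollary} \label{WDVV}
The strata span $A_\bull(\Yh_n)$. If a combination of strata vanishes in
$A_\bull(\Yh_n)$, its image under $\nu_*$ is a sum of WDVV relations.
\qed\end{corollary}

Let $X_n$ be Hassett's moduli stack of curves of genus $1$ with $n$ marked
points of very small weight \cite{Hassett}. The marked points may coincide,
and the curve is either smooth or a circle of rational curves, each with at
least one marked point. There is a reduction map $\rho:\Mbar_{1,n}\to X_n$
over $\Mbar_{1,1}$. The fibre of $X_n$ over an elliptic curve $E$ is $E^k$.
Denote its fibre over the nodal cubic by $Y_n$; we again have
$\nu:Y_n\to X_n$ and $\iota$.

\begin{definition}
A \emph{forest} $\phi$ is a stable graph of genus $1$ with a vertex of genus
$1$, its root, together with an integer $0\le a(v)\le n(v)-4$ for every
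other vertex $v$. Here $n(v)$ is the valence of $v$. The valence of the root
is denoted by $n(\phi)$.
\end{definition}

At the root, give the label $0$ to the flag leading to the tail $0$. At any
other vertex $v$, let $\psi_v$ be the cotangent class of the flag leading to
the root. If $\xi_\phi$ is the gluing map and $x$ is a class on
$X_{n(\phi)}$, put
$$
\gamma_\phi(x) = \xi_{\phi*} \Bigl( \rho^*x \times \prod_v \psi_v^{a(v)}
\Bigr) .
$$
The next result is a variant of the formula of Li \cite{Li} for wonderful
compactifications.

\begin{proposition} \label{forests}
The maps $\gamma_\phi$ give an isomorphism
$\bigoplus_\phi A_\bull(X_{n(\phi)})\cong A_\bull(\Mbar_{1,n})$. The same
holds for cohomology and for cycles modulo algebraic equivalence. On fibres,
they give isomorphisms
$$
\bigoplus_\phi A_\bull(Y_{n(\phi)}) \cong A_\bull(\Yh_n) , \qquad
\bigoplus_\phi H^\bull(E^{n(\phi)-1}) \cong H^\bull(\Fh_n) .
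$$
The first commutes with $\nu_*$ and $\iota$, and the second with monodromy.
\end{proposition}
\begin{proof}
Let $w$ be a system of weights whose partial sums $w(S)$ are distinct. We
prove the statement for Hassett's space $\Mbar_{1,w}$, using the forests in
which the tails beyond each vertex other than the root have total weight
greater than $1$. For small weights, there is nothing to prove.

Scale the weights up. When $w(S)$ passes $1$, nothing changes if $|S|=2$. If
$|S|\ge3$, we blow up the locus $\Mbar_{1,w/S}$ where the points of $S$
coincide, and the exceptional divisor is
$j:\Mbar_{1,w/S}\times\CP^{|S|-2}\to\Mbar_{1,w}$ (Section 4 of
\cite{Hassett}). The hyperplane class of the second factor is $\psi$. By the
blow-up formula (Section 6.7 of \cite{Fulton}), the new summands consist of
the classes $j_*(x\times\psi^a)$, $0\le a\le|S|-3$. By induction on $n$,
they decompose according to the new forests, namely those with a vertex
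whose set of tails is $S$. The centre is transverse to the boundary strata,
and cotangent lines at nodes are unchanged, so the old maps $\gamma_\phi$
commute with pull-back.

All of these spaces and centres are flat over $\Mbar_{1,1}$. Hence the
centres remain regularly embedded in each fibre, the blow-ups commute with
passage to the fibre, and the same argument applies there.
\end{proof}

\section{The degenerate fibre}

Write $X=X_n$ and $Y=Y_n$. In this section, we calculate the torsion in
$A_\bull(Y)$.

Let $\Sigma$ be the triangulation of $\R^k$ cut out by the hyperplanes
$y_i\in\Z$ and $y_i-y_j\in\Z$. It descends to the torus $B=\R^k/\Z^k$. The
$d$-simplices of $B$ correspond to ordered partitions
$\sigma=(A_0|\cdots|A_d)$ of $\{0,\dots,k\}$ with $0\in A_0$: the vertices
of $\sigma$ are, in order,
$$
0, \quad 1_{A_1}, \quad 1_{A_1}+1_{A_2}, \quad \dots, \quad
1_{A_1}+\dots+1_{A_d} .
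$$
The cone over $\Sigma$ is the fan of a smooth toric variety, with
coordinates $(z_1,\dots,z_k,q)$, on which $\lambda\in\Z^k$ acts by
$z_i\mapsto q^{\lambda_i}z_i$. Let $\CX$ be the quotient of the region
$|q|<\varepsilon$, as in Mumford \cite{Mumford}. Then $\CX$ is the base
change of $X$ to the disc carrying the Tate curve $\mathbb{C}^\times/q^\Z$.
Indeed, the coordinates
$z_{\pi(1)},z_{\pi(2)}/z_{\pi(1)},\dots,q/z_{\pi(k)}$ on a maximal toric
chart are the parameters smoothing the nodes of a circle of $n$ rational
curves. The special fibre of $\CX$ is $Y$, and the orbit closure $Y_\sigma$,
of dimension $k-d$, is the stratum of circles marked by $A_0,\dots,A_d$.

The topology of $\CX$ may be read off in polar coordinates. The non-negative
part of $Y$ is $B$, with the cell decomposition dual to $\Sigma$. Let
$\TT=(\R/\Z)^k$ be the torus of arguments of the $z_i$. The boundary of the
real oriented blow-up of $\CX$ along $Y$ is
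$$
L = (\R^k\times\TT\times\R/\Z)/\Z^k , \qquad
\lambda\cdot(y,\theta,\varphi) = (y+\lambda,\theta+\varphi\lambda,\varphi) .
$$
Thus $L$ is the mapping torus of the map $(y,\theta)\mapsto(y,\theta+y)$ of
$F=B\times\TT$, and $F$ is identified with a nearby fibre $E^k$. Up to
homotopy, the inclusion $\CX\setminus Y\subset\CX$ is the projection
$c:L\to Y$. Over the interior of the cell dual to $\sigma$, the restriction
of $c$ to $F$ collapses the cosets of the subtorus of $\TT$ parallel to
$\sigma$.

Let $B^{(r)}$ be the $r$-skeleton of the dual cell decomposition, and let
$F^{(r)}$ and $L^{(r)}$ be its inverse images in $F$ and $L$. Then $c$ maps
$L^{(r)}$ to the union $Y^{(r)}$ of the strata of complex dimension at most
$r$.

The ring $H=H^\bull(F)$ is the exterior algebra on classes $y_i\in H^1(B)$
and $\theta_i\in H^1(\TT)$, $1\le i\le k$. Give
$H^{a,b}=H^a(B)\otimes H^b(\TT)$ the \emph{weight} $b-a$, and let $H_w$ be
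the part of $H$ of weight $w$. The derivations
$$
e = \sum_i y_i \frac{\partial}{\partial\theta_i} , \qquad
f = \sum_i \theta_i \frac{\partial}{\partial y_i}
$$
lower and raise the weight by $2$, and $[f,e]=w$ on $H_w$. Their divided
powers $e^{(r)}=e^r/r!$ and $f^{(r)}=f^r/r!$ preserve $H$. The monodromy
around $Y$ is $T=\exp(e)$. The full monodromy group $\Gamma=\SL_2(\Z)$ also
contains $\exp(f)$, and an element which exchanges $H_w$ and $H_{-w}$.

By the representation theory of $\mathfrak{sl}_2$, the operator $e$ is
injective on $H_w$ for $w>0$. Looking at the component of highest weight, we
see that if $u\in H_0$, and $v\in H\otimes\Q$ has even degree, then
\begin{equation} \label{top}
(T-1)v\equiv u \bmod H_{<0}\otimes\Q \quad\Longrightarrow\quad
v_w=0 \text{ for } w>2 \text{ and } ev_2=u .
\end{equation}

We now attach cycles to the elements of $H_0$. If $\alpha$ is a simplicial
$d$-cocycle on $B$, and $\beta\in H^d(\TT)$ is viewed as an alternating form
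on $\Z^k$, put
$$
s(\alpha\beta) = \sum_{\sigma=(A_0|\cdots|A_d)} \alpha(\sigma) \,
\beta(1_{A_1},\dots,1_{A_d}) \, [Y_\sigma] .
$$
The class $y_i$ is represented by the cocycle whose value on an edge is its
$i$th coordinate. Taking cup products, we find that
\begin{equation} \label{explicit}
s(y_{i_1}\cdots y_{i_d}\theta_{j_1}\cdots\theta_{j_d}) =
\sum_{\substack{\sigma=(A_0|\cdots|A_d)\\ i_1\in A_1,\dots,i_d\in A_d}}
\det\bigl(1_{A_b}(j_a)\bigr)_{1\le a,b\le d} \, [Y_\sigma] .
\end{equation}

The following lemma is dual to the observation of Mikhalkin and Zharkov
\cite{MZ} that tropical cycles are annihilated by the eigenwave.

\begin{lemma} \label{defined}
The map $s$ induces a homomorphism $H_0/eH_2\to A_\bull(Y)$.
\end{lemma}
\begin{proof}
Let $\tau$ be a $(d-1)$-simplex with successive edges $u_1,\dots,u_{d-1}$.
If $\alpha$ is the coboundary of the indicator function of $\tau$, then
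$s(\alpha\beta)$ is the divisor on $Y_\tau$ of the character
$\pm\beta(-,u_1,\dots,u_{d-1})$. Thus $s$ is well defined on $H_0$.

If $\alpha\beta\in H^{d-1,d+1}$, then
$e(\alpha\beta)=\sum_i(\alpha\cup y_i)\,\partial\beta/\partial\theta_i$. The
coefficient of $[Y_\sigma]$ in the image of this expression under $s$ is a
multiple of $\beta(1_{A_d},1_{A_1},\dots,1_{A_d})=0$.
\end{proof}

Let $\spe:H^{2d}(F)\to H_{2k-2d}(Y)$ be Poincar\'e duality followed by
$c_*$. Up to sign, it is the composition of the Gysin map
$\delta:H^{2d}(F)\to H^{2d+1}(L)$ with the map $\partial$ in the exact
sequence
\begin{equation} \label{link}
H^{2d+1}(Y) \xrightarrow{c^*} H^{2d+1}(L) \xrightarrow{\partial}
H^{2d+2}_Y(\CX) = H_{2k-2d}(Y) .
\end{equation}

\begin{lemma} \label{sp}
Let $u\in H^{2d}(F)$.
\begin{enumerate}
\item If $u\in H_{<0}$, then $\spe(u)=0$.
\item If $u\in H_0$, then $s(u)$ has homology class $\pm\spe(u)$.
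\item If $\spe(u)=0$, then $u\in(T-1)H^{2d}(F)+H_{<0}$.
\end{enumerate}
\end{lemma}
\begin{proof}
The Poincar\'e dual of $\alpha\beta\in H^{a,b}$ is the product of the
cellular cycle $\sum\alpha(\sigma)\sigma^\vee$ in $B^{(k-a)}$ with a cycle
in $\TT$ dual to $\beta$. Its image lies in $Y^{(k-a)}$. If $a>d$, this
space has no homology in degree $2k-2d$, which proves (1).

If $a=d$, the image is a combination of the $[Y_\sigma]$. Counting the
inverse images of a general point, we see that the coefficient of
$[Y_\sigma]$ is $\pm\alpha(\sigma)$ times the value of $\beta$ on the
subtorus parallel to $\sigma$. The sign is independent of $\sigma$, since
the calculation is local and the ordered $d$-simplices are all equivalent
under integral affine maps. This proves (2).

If $\spe(u)=0$, then $\delta u$ is pulled back from $Y$, by \eqref{link}. It
therefore vanishes on $L^{(d)}$, because $H^{2d+1}(Y^{(d)})=0$. By the Wang
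sequence of $L^{(d)}$, the restriction of $u$ to $F^{(d)}$ equals $(T-1)v$
for some $v$ in
$$
H^{2d}(F^{(d)}) = \bigoplus_{a<d} H^{a,2d-a} \;\oplus\;
H^d(B^{(d)})\otimes H^d(\TT) .
$$
The last summand is fixed by $T$, since it is annihilated by the $y_i$. We
may thus take $v$ in the other summands, so that it extends to $F$. Finally,
$H^d(B)\to H^d(B^{(d)})$ is injective, so the kernel of restriction from
$H^{2d}(F)$ to $H^{2d}(F^{(d)})$ lies in $H_{<0}$. This proves (3).
\end{proof}

We come to the main result of this section. The exact sequence in its proof
is an integral analogue of part of the Clemens-Schmid sequence; compare
Amini and Piquerez \cite{AP}.

\begin{proposition} \label{torsion}
The map $s$ is an isomorphism from the torsion subgroup of $H_0/eH_2$ to the
torsion subgroup of $A_\bull(Y)$.
\end{proposition}
\begin{proof}
By Lemma \ref{sp} and \eqref{top}, $s$ is injective on $H_0/eH_2$. It
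suffices to show that the torsion subgroups of $A_{k-d}(Y)$ and
$H^{d,d}/eH^{d-1,d+1}$ have the same finite order. We may assume that
$d\ge1$, since both groups are $\Z$ when $d=0$.

Introduce a variable $x_v$ for each vertex $v$ of $\Sigma$. If $\mu\ne1$ is
a monomial whose support is a simplex, let $\Z_\mu$ be the constant sheaf on
the closed star of this simplex; if its support is not a simplex, let
$\Z_\mu=0$. Put $\CR^a=\bigoplus_{\deg\mu=a}\Z_\mu$ for $a>0$, and let
$\CR^0$ be the constant sheaf on $\R^k$. The stalk of $\CR^\bull$ at an
interior point of a simplex $\tau$ is the Stanley-Reisner ring of the closed
star of $\tau$.

Let $M$ be the lattice of integral affine functions on $\R^k$, and let
$\ell\in M$ act on $\CR^\bull$ by $\sum_v\ell(v)x_v$. The Koszul complex
$$
\CK : \quad \Wedge^{d+1}M\otimes\CR^0 \to \Wedge^dM\otimes\CR^1 \to \dots
\to M\otimes\CR^d \to \CR^{d+1} ,
$$
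placed in degrees $0,\dots,d+1$, is $\Z^k$-equivariant, and we view it as a
complex of sheaves on $B$. A basis of $M$ is a regular sequence in each
stalk of $\CR^\bull$, and the quotient is the cohomology ring of the smooth
complete toric variety attached to $\tau$. Hence $\CK$ has a single
cohomology sheaf, which lies in degree $d+1$ and is torsion free. Thus
$\mathbb{H}^d(B,\CK)=0$, and there is an exact sequence
$$
0 \to H^d(B,\Wedge^{d+1}M) \to \mathbb{H}^{d+1}(B,\CK^{\ge1}) \to
\mathbb{H}^{d+1}(B,\CK)
$$
whose last term is torsion free.

Closed stars are contractible, and $\Z^k$ permutes the monomials $\mu\ne1$
freely. The terms of $\CK^{\ge1}$ are therefore acyclic on $B$. It follows
that the middle group is generated by the orbits of the monomials of degree
$d+1$ supported on simplices, subject to the relations
$\sum_v\ell(v)x_v\mu=0$, where $\deg\mu=d$.

We claim that this group is $A_{k-d}(Y)$. By Lemma \ref{units}, sending
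$[Y_\sigma]$ to $\prod_{v\in\sigma}x_v$ defines a map from $A_{k-d}(Y)$ to
it. This map is surjective: a repeated factor $x_v$ of a monomial is removed
by using a function $\ell$ which equals $1$ at $v$ and $0$ at the other
vertices of the support. It is injective, since the intersection product of
toric divisors, pushed forward to $Y$, gives a left inverse.

Finally, $M$ is an extension of $H^1(\TT)$ by the constant functions, so
$\Wedge^{d+1}M$ is an extension of $H^{d+1}(\TT)$ by $H^d(\TT)$. Translation
by $\lambda$ adds to $\ell$ the value of its linear part at $\lambda$, so
the connecting homomorphism is $\pm e$. We obtain an exact sequence
$$
0 \to H^{d,d}/eH^{d-1,d+1} \to H^d(B,\Wedge^{d+1}M) \to H^{d,d+1} ,
$$
whose last term is again torsion free. The result follows.
\end{proof}

It remains to calculate $H_0/eH_2$. As a module over $\Gamma$ and the
divided powers of $e$ and $f$, the lattice $H$ is a sum of pieces indexed by
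pairs of disjoint subsets $P,Q\subset\{1,\dots,k\}$. Such a piece is
isomorphic to $(\Z^2)^{\otimes P}$, and has a basis $\omega_Q\,\zeta_I$,
$I\subset P$. Here $\omega_Q=\prod_{i\in Q}y_i\theta_i$, and $\zeta_I$ is
the product over $i\in P$, in increasing order, of $y_i$ if $i\in I$ and of
$\theta_i$ otherwise. The piece meets $H_0$ only if $|P|=2m$ is even. If
$J\subset P$ has $m-t$ elements, put
$$
v_J = e^{(t)}\zeta_J = \sum_{I\supset J,\ |I|=m} \zeta_I \in H_0 .
$$

\begin{lemma} \label{Bier}
The torsion subgroup of $H_0/eH_2$ is generated by the elements
$\omega_Qv_J$ with $t\ge2$, and $\omega_Qv_J$ has order $t$. It is the sum
of one copy of $\Z/t\Z$ for each copy of $\Sym^{2t}\Q^2$, $t\ge1$, in
$H\otimes\Q$.
\end{lemma}
\begin{proof}
This is a case of Wilson's diagonal form for inclusion matrices
\cite{Wilson}. Identify $P$ with $\{1,\dots,2m\}$, and call $J$ standard if
its $i$th smallest element is at least $2i$ for all $i$. By a theorem of
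Bier \cite{Bier} (see Theorem 1 of \cite{GKMM}), for each $r\le m$ the
elements $e^{(r-|J|)}\zeta_J$, with $J$ standard and $|J|\le r$, form a
basis of the lattice spanned by the $\zeta_I$ with $|I|=r$.

Take $r=m-1$ and $r=m$. In these bases, $e$ is diagonal, since
$e\cdot e^{(t-1)}=te^{(t)}$. There are
$\binom{2m}{m-t}-\binom{2m}{m-t-1}$ standard sets with $m-t$ elements, and
this is the multiplicity of $\Sym^{2t}\Q^2$ in $(\Q^2)^{\otimes2m}$. By
symmetry, the order of $v_J$ depends only on $m$ and $|J|$.
\end{proof}

\section{The new relations}

We first show that the torsion cycles on $Y$ die in the cohomology of $X$.

\begin{proposition} \label{vanish}
If $z\in A_\bull(Y)$ is torsion, then $\nu_*z$ vanishes in $H^\bull(X,\Z)$.
\end{proposition}
\begin{proof}
Let $h:H^{2d}(F)\to H^{2d+2}(X)$ be the Gysin map of a smooth fibre. Moving
the fibre around a loop shows that $h$ is $\Gamma$-invariant, and moving it
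to $Y$ shows that $h=\nu_*\circ\spe$. By Lemma \ref{sp}, $h$ vanishes in
negative weights. By invariance, it also vanishes in positive weights. If
$v\in H_{2t}$ with $t>0$, it follows that
$$
0 = h(v) = h(Tv) = \sum_r h(e^{(r)}v) = h(e^{(t)}v) .
$$
Hence $\nu_*s(e^{(t)}v)$ vanishes in cohomology. By Proposition
\ref{torsion} and Lemma \ref{Bier}, $z$ is a sum of classes $s(e^{(t)}v)$.
\end{proof}

To see that these cycles survive modulo algebraic equivalence, we use a
topological form of the method of Griffiths \cite{Griffiths}, which Schoen
\cite{Schoen} first applied to torsion cycles. Let $D\subset X$ be the image
of $Y$, and let $U=X\setminus D$. As in \cite{Petersen}, the essential input
is the Eichler-Shimura isomorphism.

\begin{lemma} \label{Hodge}
The Hodge numbers $h^{a,b}$ of $H^{2d+1}(U,\Q)$ vanish for
$a,b\in\{d,d+1\}$.
\end{lemma}
\begin{proof}
Since $-1\in\Gamma$ acts by $-1$ on odd cohomology, the Leray spectral
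sequence identifies this group with $H^1(\Gamma,H^{2d}(F,\Q))$. It is thus a
sum of Tate twists $H^1(\Gamma,\Sym^{2t}\Q^2)(t-d)$. The group
$H^1(\Gamma,\Sym^{2t}\Q^2)$ vanishes for $t=0$, and for $t\ge1$ its Hodge
types are among $(2t+1,0)$, $(0,2t+1)$ and $(2t+1,2t+1)$; see \cite{Zucker},
or Section 2 of \cite{Petersen}. After the twist, one of the two indices is
$d+t+1\ge d+2$.
\end{proof}

\begin{proposition} \label{survive}
\begin{enumerate}
\item If $z\in A_{k-d}(Y)$ and $\nu_*z$ vanishes in $H^\bull(X,\Q)$, then
$z+\iota_*z$ is torsion.
\item If $u\in H^{d,d}$ and $\nu_*s(u)$ is algebraically equivalent to zero,
then $24u\in eH_2$.
\end{enumerate}
\end{proposition}
\begin{proof}
The cycle $\nu_*z$ has a class $[z]_D\in H^{2d+2}_D(X)$. Its pull-back by
the \'etale map $\CX\to X$ is the class of $z+\iota_*z$ in $H_{2k-2d}(Y)$.

In case (1), the rational class $[z]_D$ has type $(d+1,d+1)$ and lies in the
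image of $H^{2d+1}(U,\Q)$, so it vanishes by Lemma \ref{Hodge}. Since $Y$ is
stratified by tori, $A_\bull(Y)\otimes\Q$ injects into $H_\bull(Y,\Q)$
(Totaro \cite{Totaro}). This proves (1).

In case (2), put $z=s(u)$. We proceed in three steps.

Step 1: We show that $[z]_D$ is the coboundary of a torsion class
$\eta\in H^{2d+1}(U)$. In this step, replace $X$ by a smooth variety
approximating it. An algebraic equivalence sweeps out a closed subset $W$ of
pure codimension $d$, containing the support of $\nu_*z$, such that $\nu_*z$
has class zero in $H^{2d+2}_W(X)$. By the exact sequence
$$
H^{2d+1}_{W\cap U}(U) \to H^{2d+2}_{W\cap D}(X) \to H^{2d+2}_W(X) ,
$$
the class $[z]_D$ is the coboundary of a class $\eta\in H^{2d+1}(U)$ which
comes from $H^{2d+1}_{W\cap U}(U)$. This group injects into
$H^1(W_{\mathrm{reg}}\cap U)(-d)$, so its Hodge types lie in $\{d,d+1\}^2$.
By Lemma \ref{Hodge}, $\eta$ is torsion.

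Step 2: Write $\eta$ as the Bockstein of a class
$\bar v\in H^{2d}(U,\Q/\Z)$. The cochains of $L$ form the cone of $T-1$ on
the cochains of $F$. As $H$ is torsion free, the restriction of $\bar v$ to
$L$ lifts to a pair of rational cochains $(a,b)$ in which $a$ is a cocycle.
The class $v\in H^{2d}(F,\Q)$ of $a$ is $\Gamma$-invariant modulo $H$. The
coboundary of $(a,b)$ is $(0,(T-1)a-db)$, so that
$\eta|_L=\pm\delta((T-1)v)$.

Now apply $\partial$. Since $\iota$ acts trivially on $H^{2d}(F)$, the cycle
$z+\iota_*z$ has class $\pm\spe(2u)$. After changing the sign of $v$ if
necessary, we find that $\spe((T-1)v-2u)=0$. By Lemma \ref{sp}(3), we may
alter $v$ by an element of $H$ so that $(T-1)v\equiv2u$ modulo $H_{<0}$. By
\eqref{top}, $v_w=0$ for $w>2$, and $ev_2=2u$.

Step 3: It remains to show that $12v_2\in H$. We calculate in
$H\otimes\Q/\Z$, where $v$ is $\Gamma$-invariant. Since $\Gamma$ exchanges
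opposite weights, $v=v_{-2}+v_0+v_2$. Invariance under $\exp(e)$ gives
$ev_2=0$, while invariance under $\exp(f)$ gives
$$
fv_{-2}=0 , \qquad fv_0+f^{(2)}v_{-2}=0 , \qquad
fv_2+f^{(2)}v_0+f^{(3)}v_{-2}=0 .
$$
The first equation implies that $3f^{(3)}v_{-2}=f^{(2)}fv_{-2}=0$. Applying
$f$ to the second, we obtain $2f^{(2)}v_0=0$. The third now shows that
$6fv_2=0$. Therefore $12v_2=6[f,e]v_2=0$.
\end{proof}

The centres blown up by $\rho$ are transverse to the strata $Y_\sigma$.
Hence $\hat s=\rho^*\circ s$ is also given by \eqref{explicit}, with the
strata of $\Yh_n$ in place of those of $Y_n$.

\begin{proof}[Proof of Theorem \ref{A}]
Let $k=2m$ and $P=\{1,\dots,2m\}$. If $\pi$ is a permutation such that
$I=\{\pi(1)<\pi(3)<\dots<\pi(2m-1)\}$, then
$$
\zeta_I = (-1)^{\binom m2}\sgn(\pi) \,
y_{\pi(1)}y_{\pi(3)}\cdots y_{\pi(2m-1)} \,
\theta_{\pi(2)}\theta_{\pi(4)}\cdots\theta_{\pi(2m)} .
$$
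In a non-zero term of \eqref{explicit}, each of $A_1,\dots,A_m$ contains one
element of $I$ and one of its complement. A stratum of circles with
$m+1\ge3$ components is mapped birationally to its image by $\nu$. Summing
over $I\supset J$, we see that
$$
\nu_*\hat s(v_J) = (-1)^{\binom m2} Z_{m,J} .
$$
Thus $Z_{m,J}$ has class $\pm\rho^*\nu_*s(v_J)$, which vanishes in
cohomology by Proposition \ref{vanish}. Since $t\hat s(v_J)=0$, Corollary
\ref{WDVV} shows that $tZ_{m,J}$ is a sum of WDVV relations. If $rZ_{m,J}$
is algebraically equivalent to zero, so is its push-forward
$\pm\nu_*s(rv_J)$. Then $24rv_J\in eH_2$ by Proposition \ref{survive}, and
$t$ divides $24r$ by Lemma \ref{Bier}.
\end{proof}

The same phenomenon occurs in every higher genus.

\begin{corollary}
Let $g\ge2$, and let $t>1$ be prime to $6$. There is an integer combination
of strata of $\Mbar_{g,2t+2}$ which vanishes in integral cohomology and has
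order $t$ modulo algebraic equivalence.
\end{corollary}
\begin{proof}
Put $n=2t+1$ and $Z=Z_{t,\emptyset}$. Let $\pi:\Mbar_{1,n+1}\to\Mbar_{1,n}$
forget the last point, and let $Z'$ be the push-forward of $\pi^*Z\times1$
by the map $\Mbar_{1,n+1}\times\Mbar_{g-1,2}\to\Mbar_{g,n+1}$ which glues at
that point. By Theorem \ref{A}, $Z'$ vanishes in cohomology and $tZ'$ is
rationally equivalent to zero. The pull-back of $Z'$ by the map
$\Mbar_{1,n+1}\to\Mbar_{g,n+1}$ which attaches a fixed smooth curve is
$-\psi\cdot\pi^*Z$, where $\psi$ is the cotangent class of the last point.
Its image under $\pi_*$ is $-nZ$, which has order $t$ modulo algebraic
equivalence, since $24n$ is prime to $t$.
\end{proof}

\section{Completeness of the relations}

We treat in turn the strata contained in $\Delta_0$ and the strata whose
graph is a tree.

\begin{lemma} \label{generate}
Every torsion element of $A_\bull(\Yh_n)$ is represented by a combination of
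strata whose image under $\nu_*$ is an integer combination of cycles induced
by the $Z_{m,J}$.
\end{lemma}
\begin{proof}
In genus $0$, the powers of $\psi$ are combinations of strata. By
Propositions \ref{forests} and \ref{torsion} and Lemma \ref{Bier}, it
therefore suffices to treat the classes $\hat s(\omega_Qv_J)$. Call a label
$i\ne0$ free if it lies in neither $P$ nor $Q$. If $Q$ is empty,
\eqref{explicit} shows that $\nu_*\hat s(v_J)$ is the pull-back of
$\pm Z_{m,J}$ by the map forgetting the free labels.

Otherwise, choose $i\in Q$, and write each monomial of $\omega_Qv_J$ as in
\eqref{explicit}, with $i_d=j_d=i$. In a non-zero term, $A_0\cup A_d$
consists of $0$, $i$ and some free labels. Fix $A_1,\dots,A_{d-1}$, and sum
over the ways of dividing these free labels between $A_0\ni0$ and
$A_d\ni i$. The result is one side of a WDVV relation at the vertex
$A_0\cup A_d$, for the flags $0$ and $i$ and the two flags on the circuit.
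We replace it by the side in which $0$ and $i$ are separated from the
circuit. This gives
$$
\hat s(\omega_Qv_J) = \pm\sum_S \xi_{S*}
\bigl( \hat s(\omega_{Q\setminus i}v_J)\times1 \bigr) ,
$$
where $S$ runs over the unions of $\{0,i\}$ with a set of free labels, and
$\xi_S$ attaches a curve of genus $0$ marked by $S$ at the point $0$. We
conclude by induction on $|Q|$.
\end{proof}

We now recall the terms of Getzler's relation. Let $\Delta_S$ be the divisor
of curves with a rational tail marked by $S$. The cycle $\delta_{2,2}$ is
the sum of the three strata $\Delta_S\cap\Delta_{S'}$ with $S$ and $S'$
complementary pairs. For $2\le a<b\le4$, the cycle $\delta_{a,b}$ is the sum
of the strata $\Delta_S\cap\Delta_{S'}$ with $S\subset S'$, $|S|=a$ and
$|S'|=b$. The other three terms of $\GG$ lie in $\Delta_0$.

Modulo WDVV relations, $\delta_{2,3}=3\delta'$, where $\delta'$ contains one
stratum for each triple $S'$. The cycles $\delta_{2,4}$ and $\delta_{3,4}$
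are products of $\Mbar_{1,1}$ with divisors on $\Mbar_{0,5}$. View
$\Mbar_{0,5}$ as the blow-up of $\CP^2$ at four points, with hyperplane
class $\psi$ and total exceptional divisor $\epsilon$. These divisors then
have classes $6\psi-3\epsilon$ and $\epsilon$, so
$-2\delta_{2,4}+6\delta_{3,4}=12\delta''$ modulo WDVV relations, where
$\delta''$ is a combination of strata representing
$\Mbar_{1,1}\times(\epsilon-\psi)$. Putting
$\GG'=\delta_{2,2}-\delta'+\delta''$, we have
\begin{equation} \label{twelve}
\GG \equiv 12\,\GG' \quad
\text{modulo WDVV relations and strata in $\Delta_0$.}
\end{equation}

Over $\Q$, the relations among trees were studied by Tavakol \cite{Tavakol}.
We need the following integral statement, whose proof uses the symbol of
Getzler's relation (Section 3 of \cite{Getzler}).

\begin{proposition} \label{trees}
If an integer combination of strata whose graphs are trees restricts to zero
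in $H^\bull(\Fh_n,\Q)$, it is an integer combination of WDVV relations and
of cycles induced by $\GG'$.
\end{proposition}
\begin{proof}
Let $C$ be the free abelian group on trees, modulo these two kinds of
relation. By \eqref{twelve} and Getzler's theorem, restriction defines a map
$C\to H^\bull(\Fh_n,\Q)$. Let $N$ be the dimension of the space of
$\Gamma$-invariants of the target. We will show that the image has rank at
least $N$, and that $C$ is generated by $N$ elements. It follows that the
map is injective.

By the first fundamental theorem of invariant theory, the ring
$H^\bull(E^k,\Q)^\Gamma$ is generated in degree $2$, and hence by the
classes of the divisors on which two of the $k+1$ points coincide. These
divisors pull back under $\rho$ to sums of divisors $\Delta_S$. The rational
span of the strata is closed under products, since cotangent classes in
genus $0$ and $1$ are combinations of boundary divisors. By Proposition
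\ref{forests}, the image of $C$ therefore spans the invariants.

The proof of Proposition \ref{forests} applies equally to the reduction map
$\Mbar_{0,S\cup\{*\}}\to\CP^{|S|-2}$. It gives a basis of
$A_\bull(\Mbar_{0,S\cup\{*\}})$ consisting of trees decorated as in a
forest, except that the vertex meeting $*$ may also carry the class
$\psi_v^{n(v)-3}$ of a point. Apply this to each branch at the vertex of
genus $1$, using Lemma \ref{units}. We find that $C$ is generated by
elements $[\phi,\Pi]$, where $\phi$ is a forest and $\Pi$ is a partition of
the flags at its root. Here, the flags in a block with more than one element
are joined to the vertex of genus $1$ through a trivalent tree. The valence
of this vertex is thus the number of blocks.

Insert $\GG'$ at four blocks $a,b,c,d$ of a partition. Omitting $\phi$ and
the other blocks from the notation, we obtain
$$
[ab|cd]+[ac|bd]+[ad|bc] \sim [a|bcd]+[b|acd]+[c|abd]+[d|abc] ,
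$$
where $\sim$ denotes equality modulo generators with fewer blocks.

Order the flags at the root of each forest, and call $\Pi$ reduced if the
blocks not containing $0$ are singletons and mutually non-crossing pairs. We
claim that the reduced generators span $C$. We argue by induction on the
number of blocks, and then by descending induction on the size of the block
containing $0$. Taking $d$ to be this block, the relation eliminates any
generator in which another block has at least three elements. Taking
$a<b<c<d$ to be single flags other than $0$, it then replaces the crossing
$[ac|bd]$ by $-[ab|cd]-[ad|bc]$. Both of these terms have fewer crossings,
which proves the claim.

The number of reduced partitions of $\{0,\dots,k\}$ is
$$
\sum_m \binom{k}{2m} \, 2^{k-2m} \, \frac{1}{m+1}\binom{2m}{m} .
$$
By the decomposition of $H$ preceding Lemma \ref{Bier}, this is the
dimension of $H^\bull(E^k,\Q)^\Gamma$. Summing over forests, we see that
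there are $N$ reduced generators.
\end{proof}

\begin{proof}[Proof of Theorem \ref{B}]
Strata in $\Delta_0$ restrict to zero on $\Fh_n$, so Proposition \ref{trees}
applies to the part of $x$ consisting of trees. A cycle induced by an
induced cycle is a sum of induced cycles. By \eqref{twelve}, $12x$ is
therefore congruent, modulo WDVV relations and cycles induced by $\GG$, to a
combination $x'$ of strata in $\Delta_0$. The cycle $x'$ again vanishes in
rational cohomology.

Let $\hat x$ be the inverse image of $x'$ in $\Yh_n$. It is invariant under
$\iota$, and $\nu_*\hat x=2x'$. By Proposition \ref{forests}, its class is
$\sum_\phi\gamma_\phi(z_\phi)$, where each $z_\phi$ is invariant under
$\iota$ and $\nu_*z_\phi$ vanishes in rational cohomology. By Proposition
\ref{survive}(1), the $z_\phi$ are torsion, and so is the class of
$\hat x$. Lemma \ref{generate} and Corollary \ref{WDVV} now express $2x'$ as
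a combination of WDVV relations and cycles induced by the $Z_{m,J}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{C}]
Let $K$ be the group in the statement, and let $K'$ be the torsion subgroup
of $A_\bull(\Yh_n)$, tensored with $\Z[1/6]$. By Propositions \ref{forests}
and \ref{torsion} and Lemma \ref{Bier},
$$
K' \cong \bigoplus_{t\ge1}(\Z/t\Z)^{\mu(n,t)}\otimes\Z[1/6] .
$$
By Corollary \ref{WDVV} and Propositions \ref{forests} and \ref{vanish},
$\nu_*$ defines a map $K'\to K$. The proof of Theorem \ref{B} shows that it
is surjective.

Since $\GG$ is rationally equivalent to zero over $\Z[1/6]$ \cite{BDL}, the
group $K$ maps to the Griffiths group tensored with $\Z[1/6]$. By
Propositions \ref{forests}, \ref{torsion} and \ref{survive}(2), the
composite map from $K'$ is injective. Hence $K'\cong K$, and $K$ injects
into the Griffiths group. Finally, $\Sym^{2t}\Q^2$ occurs in
$H^\bull(E^k,\Q)$ exactly when $2t\le k$. Thus, for $p\ge5$, the group $K$
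has $p$-torsion exactly when $2p\le n-1$.
\end{proof}

\end{document}
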